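\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\Gamma}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\FVol}{FVol}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\ori}{or}
\DeclareMathOperator{\tr}{tr}

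\begin{document}
\title{Simplicial volume of products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the best constant in Gromov's upper bound for the simplicial volume of a product, up to a factor exponential in the dimension. It is the square root of the multinomial coefficient, and products of hyperbolic manifolds attain it. In particular, the simplicial volume of a product of $m$ hyperbolic surfaces is $m!\,e^{O(m)}$ times the product of their simplicial volumes. With the same precision, we find the best constants bounding simplicial volume in terms of volume entropy and Ricci curvature, and the stable complexity of hyperbolic manifolds.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}
Let $M$ be a smooth, closed, connected, oriented manifold of dimension $n$. Its \emph{simplicial volume} is
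\[
\|M\|:=\inf\Big\{\sum_\sigma |a_\sigma| \;\Big|\; \sum_\sigma a_\sigma\sigma \text{ is a real singular cycle representing } [M]\Big\}.
\]
Three basic facts about this invariant go back to Gromov \cite{Gro} and, for the first, Thurston \cite{Thu}.
\begin{enumerate}
\item If $M$ is hyperbolic, then $\|M\|=\Vol(M)/v_n$, where $v_n$ is the largest volume of a geodesic simplex in $\Hy^n$. For a hyperbolic surface $\Sigma$, this reads $\|\Sigma\|=2|\chi(\Sigma)|$.
\item If $\Ric\geq -(n-1)$, then $\|M\|\leq n!\,(n-1)^n\Vol(M)$.
\item If $M=M_1\times\cdots\times M_m$ with $\dim M_i=k_i$, then
\begin{equation}\label{eq:gromov}
\prod_{i=1}^m\|M_i\|\;\leq\;\|M\|\;\leq\;\binom{n}{k_1,\ldots,k_m}\prod_{i=1}^m\|M_i\|.
\end{equation}
\end{enumerate}
The book \cite{Fri} gives an account of the subject.

In this work, we ask where the truth lies between the two sides of \eqref{eq:gromov}. The basic test case is the ratio
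\[
\rho_m:=\frac{\|\Sigma_1\times\cdots\times\Sigma_m\|}{\|\Sigma_1\|\cdots\|\Sigma_m\|}
\]
for closed hyperbolic surfaces $\Sigma_i$. By the proportionality principle, $\rho_m$ does not depend on the surfaces, and every closed manifold $M$ covered by $(\Hy^2)^m$ has $\|M\|=2^m\rho_m|\chi(M)|$. Bucher \cite{Buc} proved that $\rho_2=3/2$. To our knowledge, even the order of growth of $\rho_m$ has been open. Her theorem and \eqref{eq:gromov} leave the whole range between $e^{O(m)}$ and $(m!)^2e^{O(m)}$.

Our results answer this and related questions up to factors exponential in the dimension. We do not determine the bases of the exponentials.

\subsection{The product inequality}
In Section~\ref{sec:upper}, we prove that for all manifolds
\[
\|M_1\times\cdots\times M_m\|\leq \pi^n\binom{n}{k_1,\ldots,k_m}^{1/2}\prod_{i=1}^m\|M_i\|
\]
(Theorem~\ref{thm:upper}). In Sections~\ref{sec:lower} and~\ref{sec:hyperbolic}, we show that the reverse inequality holds, with $\pi^{-n}$ in place of $\pi^n$, whenever the factors are hyperbolic (Theorem~\ref{thm:hyperbolic}). So the square root is correct for every choice of dimensions $k_i\geq2$. For surfaces we obtain (Theorem~\ref{thm:surfaces})
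\[
4^{-m}\,m!\;\leq\;\rho_m\;\leq\;\pi^m\,m!.
\]
In Section~\ref{sec:powers}, we show that $\|M^m\|$ grows faster than any exponential as soon as $\|M\|>0$ (Theorem~\ref{thm:powers}).

\subsection{Entropy and Ricci curvature}
Let $h$ be the volume entropy of a Riemannian metric on $M$. Gromov bounded $\|M\|$ by a multiple of $h^n\Vol(M)$. The best constant that we know of is $n!/n^{n/2}$, due to Besson, Courtois and Gallot \cite{BCG91}; see also \cite{Kot}. In Theorem~\ref{thm:entropy}, we divide this constant by $\sqrt{(n+1)!}$. The resulting inequality, and the version of fact (2) that it implies, are within a factor $O(e^{n/2})$ of equality for hyperbolic manifolds.

\subsection{Triangulations}
The stable complexity $\sigma_\infty(M)$ measures the number of simplices per sheet needed to triangulate finite covers of $M$. It is at least $\|M\|$, and Francaviglia, Frigerio and Martelli \cite{FFM} showed that the inequality is strict for hyperbolic manifolds of dimension at least $4$. In Section~\ref{sec:stable}, we prove that $\sigma_\infty(M)\leq O(e^{n/2})\|M\|$ for all closed hyperbolic manifolds (Theorem~\ref{thm:stable}).

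\subsection{Method and earlier work}
We work with differential forms on the simplex of probability measures on the fundamental group, equipped with the Fisher metric (Section~\ref{sec:forms}). This is the setting of Gromov's smoothing \cite{Gro} and of the spherical volume of \cite{BCG91}. For the upper bounds, we write a Whitney form as the expectation of a random determinant and estimate it by its second moment.

For the lower bounds, we wedge together one form for each factor. In dimension at least $3$, the form comes from the barycenter method of \cite{BCG95}, which Lafont and Schmidt \cite{LS} applied to simplicial volume. Connell and Farb \cite{CF} and Merlin \cite{Mer} studied the related problem of the minimal entropy of products. The barycenter estimate fails for surfaces, and there we build a form from a random Farey tessellation.

\subsection{Further directions}
Section~\ref{sec:further} lists the questions that remain open.

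\section{Forms on the simplex of a group}\label{sec:forms}
Throughout, the manifolds $M$ and $M_i$ are smooth, closed, connected, oriented, and of positive dimension. We write $\Delta^k$ for the standard simplex, with barycentric coordinates $t_0,\ldots,t_k$.

\subsection{Cocycles and forms}
Let $\G=\pi_1(M)$ and $n=\dim M$. Let $C_*(\G)$ be the homogeneous chain complex, in which $C_q(\G)$ has basis $\G^{q+1}$. It is a free resolution of $\R$ over $\R\G$, and its coinvariants compute $H_*(\G;\R)$. We also write $[M]$ for the image of the fundamental class in $H_n(\G;\R)$. A \emph{cocycle} will always mean a $\G$-invariant cocycle $c:\G^{q+1}\to\R$. We use the mapping theorem and the duality principle in the following form.

\begin{theorem}[\cite{Gro}; see also \cite{Fri}]\label{thm:duality}
The simplicial volume $\|M\|$ is the infimum of the $\ell^1$-norms of the cycles in $C_n(\G)_\G$ that represent $[M]$. It is also the supremum of $\langle c,[M]\rangle$ over alternating $n$-cocycles $c$ with $\|c\|_\infty\leq1$.
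\end{theorem}

Let $\Delta(\G)$ be the set of finitely supported probability measures $t=(t_\gamma)$ on $\G$. A \emph{face} of $\Delta(\G)$ is the simplex of measures supported in a given finite set.

\begin{defin}
A \emph{$k$-form on $\G$} is a family of smooth closed $k$-forms on the faces of $\Delta(\G)$, compatible with restriction and invariant under $\G$. We identify $\sigma=(\gamma_0,\ldots,\gamma_k)$ with the affine map $\Delta^k\to\Delta(\G)$ given by $t\mapsto\sum_j t_j\delta_{\gamma_j}$. For a $k$-form $\omega$ on $\G$, define
\[
I(\omega)(\sigma):=\int_{\Delta^k}\sigma^*\omega.
\]
This is a cocycle by Stokes' theorem. When $k=n$, we write $\omega[M]:=\langle I(\omega),[M]\rangle$.
\end{defin}

\begin{ex}\label{ex:whitney}
The \emph{Whitney form} \cite{Whi} of an alternating $k$-cocycle $c$ is
\[
W(c):=\sum_{\gamma_0,\ldots,\gamma_k}c(\gamma_0,\ldots,\gamma_k)\,t_{\gamma_0}\,dt_{\gamma_1}\wedge\cdots\wedge dt_{\gamma_k}.
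\]
Since $\sum t_\gamma=1$ and $\sum dt_\gamma=0$, we have $dW(c)=W(\delta c)=0$. Its pullback by $\sigma\in\G^{k+1}$ is $k!\,c(\sigma)\,dt_1\wedge\cdots\wedge dt_k$. Thus $I(W(c))=c$.
\end{ex}

A \emph{partition of unity} for $M$ is an equivariant map $p:\widetilde M\to\Delta(\G)$ that sends each compact set into a face and is Lipschitz there. If $\G=\G_1\times\cdots\times\G_m$ and $\sigma_i\in\G_i^{k_i+1}$, we let
\[
\sigma_1\otimes\cdots\otimes\sigma_m:\Delta^{k_1}\times\cdots\times\Delta^{k_m}\to\Delta(\G)
\]
send $(t^{(1)},\ldots,t^{(m)})$ to the product of the measures $\sigma_i(t^{(i)})$.

\begin{lemma}\label{lem:evaluate}
Let $\omega$ be an $n$-form on $\G$.
\begin{enumerate}
\item For every partition of unity $p$, we have $\omega[M]=\int_Mp^*\omega$.
\item Suppose that $M=M_1\times\cdots\times M_m$ and $\G_i=\pi_1(M_i)$, and that $z_i=\sum_\sigma a_{i,\sigma}\sigma$ is a cycle in $C_{k_i}(\G_i)_{\G_i}$ representing $[M_i]$. Then
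\[
\omega[M]=\sum_{\sigma_1,\ldots,\sigma_m}a_{1,\sigma_1}\cdots a_{m,\sigma_m}\int_{\Delta^{k_1}\times\cdots\times\Delta^{k_m}}(\sigma_1\otimes\cdots\otimes\sigma_m)^*\omega.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $S_*$ be the complex spanned by the Lipschitz singular simplices in the faces of $\Delta(\G)$. By convexity, the augmented complex $S_*$ is acyclic. Hence any two equivariant, augmentation-preserving chain maps from a complex of free $\R\G$-modules to $S_*$ are equivariantly chain homotopic. By Stokes' theorem, they give the same integral of $\omega$ on each cycle of coinvariants. One such map factors through $C_*(\G)\to S_*$, and for it the integral is the value of $I(\omega)$ on the corresponding class in $H_n(\G;\R)$.

For (1), take the simplicial chains of a smooth triangulation of $M$ lifted to $\widetilde M$, and the chain map induced by $p$. For (2), take the free resolution $C_*(\G_1)\otimes\cdots\otimes C_*(\G_m)$, in which $z_1\otimes\cdots\otimes z_m$ represents $[M]$ by the K\"unneth formula. The maps $\sigma_1\otimes\cdots\otimes\sigma_m$, together with the shuffle triangulations of their domains, define a chain map to $S_*$.
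\end{proof}

\subsection{The Fisher metric}
The \emph{Fisher metric} on the relative interior of a simplex is $\sum_\gamma dt_\gamma^2/t_\gamma$. The map $t\mapsto(2\sqrt{t_\gamma})$ is an isometry onto an orthant of a sphere of radius $2$. By Dirichlet's integral, the volume of $\Delta^k$ in this metric is
\[
s_k:=\int_{\Delta^k}\frac{dt_1\cdots dt_k}{\sqrt{t_0t_1\cdots t_k}}=\frac{\pi^{(k+1)/2}}{\left(\frac{k-1}{2}\right)!},
\]
where the factorial is defined by Euler's gamma function.

\begin{lemma}\label{lem:sk}
For $k\geq1$, we have $s_k\sqrt{k!}\leq\pi^k$.
\end{lemma}
\begin{proof}
We have $s_1=\pi$ and $s_2=2\pi$, so the claim holds for $k=1,2$. Replacing $k$ by $k+2$ multiplies the left side by $2\pi\sqrt{(k+2)/(k+1)}\leq\sqrt6\,\pi<\pi^2$.
\end{proof}

\begin{defin}
Let $p$ be a Lipschitz map from a manifold $N$, possibly with corners, to a simplex. Almost everywhere on $N$, put $g_p:=\sum_{p_\gamma>0}dp_\gamma^2/p_\gamma$. The \emph{Fisher volume} of $p$ is $\FVol(p):=\int_N\sqrt{\det g_p}$. For a partition of unity, $g_p$ descends to $M$, and we integrate over $M$.
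\end{defin}

Note that $dp_\gamma=0$ almost everywhere on the set where $p_\gamma=0$.

\begin{lemma}\label{lem:fisher}
The Fisher metric has the following properties.
\begin{enumerate}
\item Pushing measures forward along a map of sets does not increase $g_p$.
\item For the product measures $p(x)\otimes q(y)$, we have $g_{p\otimes q}=g_p\oplus g_q$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), apply the Cauchy--Schwarz inequality $(\sum dp_\gamma)^2/\sum p_\gamma\leq\sum dp_\gamma^2/p_\gamma$ to each fiber of the map. For (2), expand $\sum p_\gamma q_\delta(d\log p_\gamma+d\log q_\delta)^2$. The mixed term is $2(\sum dp_\gamma)(\sum dq_\delta)=0$.
\end{proof}

\section{Upper bounds from random determinants}\label{sec:upper}
The main theorem of this section is the following product inequality.

\begin{theorem}\label{thm:upper}
Let $\dim M_i=k_i$ and $n=k_1+\cdots+k_m$. Then
\[
\|M_1\times\cdots\times M_m\|\leq\sqrt{\frac{n!}{n+1}}\;\prod_{i=1}^m s_{k_i}\|M_i\|\leq\pi^n\binom{n}{k_1,\ldots,k_m}^{1/2}\prod_{i=1}^m\|M_i\|.
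\]
\end{theorem}

We start from a classical identity for random determinants. For $X_0,\ldots,X_n\in\R^n$, let $D(X_0,\ldots,X_n)$ be the determinant of the matrix with rows $(1,X_j)$.

\begin{lemma}\label{lem:det}
If $X_0,\ldots,X_n$ are independent copies of a bounded random vector $X\in\R^n$, then
\[
\frac{1}{n+1}\,\E\,|D(X_0,\ldots,X_n)|\leq\sqrt{\frac{n!}{n+1}}\,\sqrt{\det\Cov(X)}.
\]
\end{lemma}
\begin{proof}
Put $Y=(1,X)$, with coordinates $Y^0,\ldots,Y^n$. Expanding both factors of $D^2$ over permutations and using independence gives
\[
\E D^2=\sum_{\alpha,\beta\in S_{n+1}}\operatorname{sgn}(\alpha\beta)\prod_{j=0}^n\E\big[Y^{\alpha(j)}Y^{\beta(j)}\big]=(n+1)!\,\det\E[YY^T].
\]
Taking a Schur complement, $\det\E[YY^T]=\det\Cov(X)$. Now use $\E|D|\leq(\E D^2)^{1/2}$.
\end{proof}

\begin{prop}\label{prop:key}
Let $c$ be an alternating $n$-cocycle with $\|c\|_\infty\leq1$, and let $p$ be a Lipschitz map from an $n$-manifold to a face of $\Delta(\G)$. Then, almost everywhere and as densities,
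\[
|p^*W(c)|\leq\sqrt{\frac{n!}{n+1}}\,\sqrt{\det g_p}.
\]
\end{prop}
\begin{proof}
Work in local coordinates at an interior point where $p$ is differentiable. Choose $\gamma_0,\ldots,\gamma_n$ independently with law $p$, and put $X_j=d\log p_{\gamma_j}$. Then $\E X_j=\sum dp_\gamma=0$ and $\Cov(X_j)=g_p$. By the definition of $W(c)$,
\[
p^*W(c)=\E\big[c(\gamma_0,\ldots,\gamma_n)\,X_1\wedge\cdots\wedge X_n\big].
\]
Since $c$ is alternating and the $\gamma_j$ are exchangeable, the right side is unchanged if we replace $X_1\wedge\cdots\wedge X_n$ by $(-1)^jX_0\wedge\cdots\widehat{X_j}\cdots\wedge X_n$. The sum of these $n+1$ expressions is the expansion of $D(X_0,\ldots,X_n)$ along its first column. Therefore
\[
p^*W(c)=\frac1{n+1}\,\E\big[c(\gamma_0,\ldots,\gamma_n)\,D(X_0,\ldots,X_n)\big]\,dx_1\wedge\cdots\wedge dx_n,
\]
and Lemma~\ref{lem:det} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
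Let $M$ be the product, let $c$ be as in Proposition~\ref{prop:key}, and let the cycles $z_i$ be as in Lemma~\ref{lem:evaluate}(2). By Lemma~\ref{lem:fisher}, each map $\sigma_1\otimes\cdots\otimes\sigma_m$ has Fisher volume at most $s_{k_1}\cdots s_{k_m}$. Applying Lemma~\ref{lem:evaluate}(2) to $W(c)$, we get
\[
\langle c,[M]\rangle\leq\sqrt{\frac{n!}{n+1}}\;\prod_{i=1}^m\Big(s_{k_i}\sum_\sigma|a_{i,\sigma}|\Big).
\]
Take the supremum over $c$ and the infimum over the $z_i$. Theorem~\ref{thm:duality} gives the first inequality, and Lemma~\ref{lem:sk} gives the second.
\end{proof}

The \emph{volume entropy} of a Riemannian metric on $M$ is $h=\lim_{R\to\infty}R^{-1}\log\Vol B(o,R)$, where $B(o,R)$ is a ball in $\widetilde M$. For $s>h$, the series $\sum_\gamma e^{-s\,d(x,\gamma o)}$ converges uniformly on compact sets.

\begin{theorem}\label{thm:entropy}
For every Riemannian metric on an $n$-manifold $M$,
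\[
\|M\|\leq\sqrt{\frac{n!}{n+1}}\,\Big(\frac h{\sqrt n}\Big)^n\Vol(M).
\]
\end{theorem}
\begin{proof}
Fix $s>h$. For large $R$, define a partition of unity by
\[
f_\gamma(x)=\big(e^{-s\,d(x,\gamma o)/2}-e^{-sR/2}\big)_+,\qquad p_\gamma=\frac{f_\gamma^2}{\sum_\delta f_\delta^2}.
\]
The vector $(\sqrt{p_\gamma})$ is the radial projection of $(f_\gamma)$ to the unit sphere, and $g_p=4\sum(d\sqrt{p_\gamma})^2$. Hence
\[
\tr g_p\leq\frac{4\sum_\gamma|df_\gamma|^2}{\sum_\gamma f_\gamma^2}\leq s^2\,\frac{\sum_\gamma e^{-s\,d(x,\gamma o)}}{\sum_\gamma f_\gamma^2}.
\]
The right side tends to $s^2$ uniformly as $R\to\infty$. Since $\det g_p\leq(\tr g_p/n)^n$, we have $\FVol(p)\leq(1+o(1))(s/\sqrt n)^n\Vol(M)$. Combine Theorem~\ref{thm:duality}, Lemma~\ref{lem:evaluate}(1) and Proposition~\ref{prop:key}, and let $R\to\infty$ and then $s\to h$.
\end{proof}

For $n\geq2$, define
\begin{equation}\label{eq:kappa}
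\kappa_n:=v_n\sqrt{\frac{n!}{n+1}}\,\Big(\frac{n-1}{\sqrt n}\Big)^n.
\end{equation}
Since $v_n\sim e\sqrt n/n!$ (see \cite{HM}), Stirling's formula gives $\kappa_n\sim(2\pi n)^{-1/4}e^{n/2}$.

\begin{cor}\label{cor:ricci}
If $n\geq2$ and $\Ric\geq-(n-1)$, then $\|M\|\leq\kappa_n\Vol(M)/v_n$. Neither this inequality nor Theorem~\ref{thm:entropy} can be improved by a factor larger than $\kappa_n$.
\end{cor}
\begin{proof}
Bishop's comparison theorem gives $h\leq n-1$. A hyperbolic manifold has $h=n-1$ and $\|M\|=\Vol(M)/v_n$.
\end{proof}

\begin{ex}
For $n=3$, Corollary~\ref{cor:ricci} gives $\|M\|\leq1.89\Vol(M)$. The constant coming from \cite{BCG91} is about $9.24$, and hyperbolic manifolds have $\|M\|\approx0.985\Vol(M)$.
\end{ex}

\section{Lower bounds from wedge products}\label{sec:lower}
Let $M=M_1\times\cdots\times M_m$, with $\G_i=\pi_1(M_i)$ and $k_i=\dim M_i$. A tuple $\sigma\in\G^{n+1}$ has coordinates $\sigma_i\in\G_i^{n+1}$, which we view as affine maps $\Delta^n\to\Delta(\G_i)$.

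\begin{prop}\label{prop:wedge}
Let $\omega_i$ be a $k_i$-form on $\G_i$ for each $i$. Suppose that
\[
\Big|\int_{\Delta^n}\sigma_1^*\omega_1\wedge\cdots\wedge\sigma_m^*\omega_m\Big|\leq B\qquad\text{for all }\sigma\in\G^{n+1}.
\]
Then $B\,\|M\|\geq\prod_i|\omega_i[M_i]|$.
\end{prop}
\begin{proof}
Let $\mu_i:\Delta(\G)\to\Delta(\G_i)$ take the $i$-th marginal, and put $\Omega=\mu_1^*\omega_1\wedge\cdots\wedge\mu_m^*\omega_m$. This is an $n$-form on $\G$, and the hypothesis says that $\|I(\Omega)\|_\infty\leq B$. So $|\Omega[M]|\leq B\|M\|$ by Theorem~\ref{thm:duality}. The marginals of a product measure are its factors. Thus Lemma~\ref{lem:evaluate}(2) and Fubini's theorem give $\Omega[M]=\prod_i\omega_i[M_i]$.
\end{proof}

We use two norms for an alternating $k$-form $\alpha$ on a Euclidean space. The first is the Euclidean norm $|\alpha|$. The second is the \emph{mass norm} $|\alpha|_1$, the infimum of $\sum_a|\alpha_a|$ over all expressions $\alpha=\sum_a\alpha_a$ in which each $\alpha_a$ is a wedge product of $1$-forms. Pulling back by a linear contraction increases neither norm. By Hadamard's inequality,
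\begin{equation}\label{eq:hadamard}
|\alpha_1\wedge\cdots\wedge\alpha_m|\leq|\alpha_1|_1\cdots|\alpha_m|_1.
\end{equation}
For a form on a group, the norms at a point $t$ are taken with respect to the Fisher metric on the face that has $t$ in its relative interior.

\begin{cor}\label{cor:mass}
If $|\omega_i|_1\leq J_i$ everywhere, where $J_i>0$, then
\[
\|M\|\geq\frac1{s_n}\prod_{i=1}^m\frac{|\omega_i[M_i]|}{J_i}.
\]
\end{cor}
\begin{proof}
By Lemma~\ref{lem:fisher}(1), the differential of $\sigma_i$ is a contraction at each interior point of $\Delta^n$. By \eqref{eq:hadamard}, we may take $B=s_nJ_1\cdots J_m$ in Proposition~\ref{prop:wedge}.
\end{proof}

\section{Products of hyperbolic manifolds}\label{sec:hyperbolic}
We now show that the square root in Theorem~\ref{thm:upper} is correct.

\begin{theorem}\label{thm:hyperbolic}
Let $M_1,\ldots,M_m$ be hyperbolic manifolds of dimensions $k_i\geq2$, and let $n=\sum k_i$. Then
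\[
\pi^{-n}\binom{n}{k_1,\ldots,k_m}^{1/2}\leq\frac{\|M_1\times\cdots\times M_m\|}{\|M_1\|\cdots\|M_m\|}\leq\pi^n\binom{n}{k_1,\ldots,k_m}^{1/2}.
\]
\end{theorem}

In view of Corollary~\ref{cor:mass}, we need a form of small mass norm for each factor.

\subsection{The barycenter form}
We use the following algebraic inequality of Besson, Courtois and Gallot.

\begin{lemma}[{\cite[Appendix B]{BCG95}}]\label{lem:BCG}
If $k\geq3$ and $H$ is a positive definite symmetric $k\times k$ matrix of trace $1$, then
\[
\frac{\sqrt{\det H}}{\det(\mathrm{Id}-H)}\leq\Big(\frac{\sqrt k}{k-1}\Big)^k.
\]
\end{lemma}

The inequality also holds for positive semidefinite $H$ of trace less than $1$. Indeed, the left side is zero if $H$ is singular, and otherwise it increases when $H$ is scaled up to have trace $1$. The next proof is the usual barycenter argument, as in \cite{BCG95,LS}.

\begin{prop}\label{prop:bary}
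Let $M$ have dimension $k\geq3$ and sectional curvature at most $-1$. There is a $k$-form $\omega$ on $\pi_1(M)$ with $\omega[M]=\Vol(M)$ and $|\omega|_1\leq(\sqrt k/(k-1))^k$.
\end{prop}
\begin{proof}
Fix $o\in\widetilde M$ and put $\beta_\gamma(x)=\log\cosh d(x,\gamma o)$. These functions are smooth and proper, and $|d\beta_\gamma|<1$. Hessian comparison gives $\Hess\cosh d\geq(\cosh d)\,\mathrm{Id}$, and so
\[
\Hess\beta_\gamma\geq\mathrm{Id}-d\beta_\gamma\otimes d\beta_\gamma>0.
\]
For $t\in\Delta(\G)$, let $b(t)$ be the unique minimum point of $\sum t_\gamma\beta_\gamma$. The map $b$ is equivariant, and it is smooth on each face by the implicit function theorem. Let $\omega$ be the pullback by $b$ of the volume form. If $p$ is a partition of unity, then $b\circ p$ is equivariantly homotopic to the identity along geodesics. By Lemma~\ref{lem:evaluate}(1), $\omega[M]=\Vol(M)$.

At the point $b(t)$, put
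\[
H=\sum_\gamma t_\gamma\,d\beta_\gamma\otimes d\beta_\gamma,\qquad K=\sum_\gamma t_\gamma\Hess\beta_\gamma\geq\mathrm{Id}-H.
\]
Differentiating $\sum t_\gamma\nabla\beta_\gamma(b(t))=0$ gives $db=-K^{-1}A$, where $A(\dot t)=\sum\dot t_\gamma\nabla\beta_\gamma$. On the space of all vectors $\dot t$ supported in the support of $t$, with squared norm $\sum\dot t_\gamma^2/t_\gamma$, we have $AA^*=H$. Restricting $A$ to the hyperplane $\sum\dot t_\gamma=0$ can only decrease $AA^*$. Since $\omega$ is the pullback of a top-degree form, it is a wedge product of $1$-forms at each point. Thus
\[
|\omega|_1=|\omega|\leq\frac{\sqrt{\det H}}{\det K}\leq\frac{\sqrt{\det H}}{\det(\mathrm{Id}-H)}.
\]
As $\tr H<1$, Lemma~\ref{lem:BCG} finishes the proof.
\end{proof}

\subsection{The Farey form}\label{sub:farey}
For $k=2$, the left side of Lemma~\ref{lem:BCG} is unbounded. We replace the barycenter by the centroid of a weighted tree.

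Let $\Sigma=\G\backslash\Hy^2$ with $\G\subset\PSL_2(\R)$. Fix $\xi\in\partial\Hy^2$, and regard $t\in\Delta(\G)$ as the measure $\sum t_\gamma\delta_{\gamma\xi}$ on the circle. Let $\ori(\gamma_0,\gamma_1,\gamma_2)\in\{0,\pm1\}$ be the cyclic orientation of $\gamma_0\xi,\gamma_1\xi,\gamma_2\xi$. The cocycle $\pi\cdot\ori$ is the signed area of the ideal triangle, and it represents the class of the area form. Therefore
\begin{equation}\label{eq:or}
\langle\ori,[\Sigma]\rangle=\Vol(\Sigma)/\pi=\|\Sigma\|.
\end{equation}

Let $Q\subset\Delta^2$ be the open triangle on which all three coordinates are less than $1/2$. On the sphere of radius $2$, each of the three corners of $\Delta^2\setminus Q$ is a quarter of a cap of angular radius $\pi/4$. So the Fisher area of $Q$ is
\[
a:=2\pi-3\cdot2\pi\big(1-1/\sqrt2\big)=(3\sqrt2-4)\pi=0.762\ldots.
\]
Choose a smooth $2$-form $\eta$ of integral $1$, compactly supported in $Q$ and invariant under cyclic permutations of the coordinates.

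Let $T$ be the image of the Farey tessellation under an element of $\PSL_2(\R)$, and suppose that no point $\gamma\xi$ is a vertex of $T$. The vertices of a triangle $\tau\in T$ cut the circle into arcs $A_0,A_1,A_2$, listed in positive cyclic order. Define
\[
\phi_\tau(t):=\big(t(A_0),t(A_1),t(A_2)\big)\in\Delta^2,\qquad\omega_T:=\sum_{\tau\in T}\phi_\tau^*\eta.
\]

\begin{lemma}\label{lem:tree}
For each $t$, at most one triangle $\tau\in T$ has $\phi_\tau(t)\in Q$. On each face of $\Delta(\G)$, the sum defining $\omega_T$ is finite. Moreover, $\int_{\Delta^2}\sigma^*\omega_T=\ori(\sigma)$ for all $\sigma\in\G^3$.
\end{lemma}
\begin{proof}
Let $\tau\neq\tau'$. The arc of $\tau$ on the side of $\tau'$ and the arc of $\tau'$ on the side of $\tau$ together cover the circle, except possibly for vertices of $T$. So one of them has mass at least $1/2$. This proves the first claim.

The dual graph of $T$ is a trivalent tree, and distinct points of the circle that are not vertices of $T$ determine distinct ends of this tree. Hence three distinct points $\gamma_j\xi$ lie in three different arcs of exactly one triangle $\tau$, the median of the three ends. A point of $Q$ has three positive coordinates, so only medians of triples of vertices of a face contribute to $\omega_T$ on that face. This proves the second claim.

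For the third, both sides vanish if two of the points $\gamma_j\xi$ coincide. Otherwise only the median $\tau$ contributes, and $\phi_\tau\circ\sigma$ is a permutation of the coordinates of $\Delta^2$ with sign $\ori(\sigma)$.
\end{proof}

\begin{prop}\label{prop:farey}
For every $\eps>0$, there is a $2$-form $\omega$ on $\pi_1(\Sigma)$ with $\omega[\Sigma]=\|\Sigma\|$ and $|\omega|_1\leq(1+\eps)/a$.
\end{prop}
\begin{proof}
The Farey tessellation is invariant under the lattice $\PSL_2(\Z)$. The invariant probability measure on $\PSL_2(\R)/\PSL_2(\Z)$ therefore defines a random tessellation $T$ whose law is $\G$-invariant. Almost surely, none of the countably many points $\gamma\xi$ is a vertex of $T$. Put $\omega:=\E\,\omega_T$. On a given face, $\omega_T$ takes only finitely many values, so $\omega$ is smooth and closed. It is invariant because $\gamma^*\omega_{\gamma T}=\omega_T$. By Lemma~\ref{lem:tree}, $I(\omega)=\ori$, and \eqref{eq:or} gives $\omega[\Sigma]=\|\Sigma\|$. So far the choice of $\eta$ was arbitrary.

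Now choose $\eta$ with Fisher norm at most $(1+\eps)/a$. By Lemma~\ref{lem:tree}, at each point $\omega_T$ is either zero or a single pullback $\phi_\tau^*\eta$. By Lemma~\ref{lem:fisher}(1), $d\phi_\tau$ is a contraction. Thus $|\omega_T|_1\leq(1+\eps)/a$, and the same bound holds for the average.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyperbolic}]
The upper bound is Theorem~\ref{thm:upper}. For the lower bound, put
\[
F_i=a\|M_i\|\ \text{ if }k_i=2,\qquad F_i=\Big(\frac{k_i-1}{\sqrt{k_i}}\Big)^{k_i}\Vol(M_i)\ \text{ if }k_i\geq3.
\]
Corollary~\ref{cor:mass} and Propositions~\ref{prop:bary} and~\ref{prop:farey} give $\|M_1\times\cdots\times M_m\|\geq F_1\cdots F_m/s_n$. We claim that $F_i\geq\|M_i\|/\sqrt{k_i!}$. For $k_i=2$ this holds because $a>1/\sqrt2$. For $k_i\geq3$ it follows from Theorem~\ref{thm:entropy} with $h=k_i-1$. Finally, $1/s_n\geq\pi^{-n}\sqrt{n!}$ by Lemma~\ref{lem:sk}.
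\end{proof}

\subsection{Products of surfaces}
When all the factors are surfaces, both constants can be improved.

\begin{theorem}\label{thm:surfaces}
For all $m\geq1$,
\[
4^{-m}m!\;\leq\;\Big(\frac{\sqrt{27}}8\Big)^m\frac{(2m)!}{(2m+1)^{m+1/2}}\;\leq\;\rho_m\;\leq\;\Big(\frac\pi2\Big)^m\sqrt{\frac{(2m)!}{2m+1}}\;\leq\;\pi^mm!.
\]
\end{theorem}
\begin{proof}
Let $n=2m$. The distance in $(\Hy^2)^m$ is at least $m^{-1/2}$ times the sum of the distances in the factors. So the product metric has entropy at most $\sqrt m$. Its volume is $\pi^m\prod\|\Sigma_i\|$. Theorem~\ref{thm:entropy} gives the third inequality, and the fourth follows from $(2m)!\leq4^m(m!)^2$.

For the second inequality, note that $Q$ has area $1/8$ with respect to $dt_1dt_2$. We use the forms $\omega_i=\E\,\omega_{T_i}$ from the proof of Proposition~\ref{prop:farey}, with $\eta$ now chosen so that $|\eta|\leq(8+\eps)\,dt_1dt_2$ as densities. Fix $\sigma\in\G^{n+1}$, tessellations $T_1,\ldots,T_m$, and a point of $\Delta^n$. By Lemma~\ref{lem:tree}, at this point $\bigwedge_i\sigma_i^*\omega_{T_i}$ is either zero or the pullback of $\eta\times\cdots\times\eta$ by a single affine map
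\[
(\phi_{\tau_1}\circ\sigma_1,\ldots,\phi_{\tau_m}\circ\sigma_m):\Delta^n\to(\Delta^2)^m.
\]
The arcs of $\tau_i$ divide the $N=n+1$ vertices of $\Delta^n$ into three classes, of sizes $Nq_0$, $Nq_1$ and $Nq_2$, say. Up to sign, the Jacobian of the affine map is the determinant of the $N\times N$ matrix whose rows are the all-ones vector and, for each $i$, the indicator vectors of two of these classes. After projection orthogonally to the all-ones vector, such a pair of rows has Gram determinant
\[
N^2\big(q_1(1-q_1)q_2(1-q_2)-q_1^2q_2^2\big)=N^2q_0q_1q_2\leq N^2/27.
\]
By \eqref{eq:hadamard}, the Jacobian is at most $\sqrt N\,(N/\sqrt{27})^m$ in absolute value. Integrate over $\Delta^n$, which has Lebesgue measure $1/n!$, and average over independent tessellations. Proposition~\ref{prop:wedge} then applies with
\[
B=\frac{\sqrt N}{n!}\Big(\frac{(8+\eps)N}{\sqrt{27}}\Big)^m.
\]
Letting $\eps\to0$ proves the second inequality.

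Call this lower bound $L_m$. Then $L_1=1/4$. Since $(1-1/x)^x$ is increasing for $x>1$,
\[
\frac{L_{m+1}}{L_m}=\frac{\sqrt{27}}4(m+1)\Big(\frac{2m+1}{2m+3}\Big)^{m+3/2}\geq\frac{\sqrt{27}}4\Big(\frac35\Big)^{5/2}(m+1)>\frac{m+1}4.
\]
The first inequality follows by induction.
\end{proof}

\begin{ex}
For ten surfaces, Theorem~\ref{thm:surfaces} gives $425\leq\rho_{10}\leq3.2\cdot10^{10}$. Grouping the factors in pairs and using $\rho_2=3/2$ in \eqref{eq:gromov} gives only $7.5\leq\rho_{10}\leq2.4\cdot10^{12}$.
\end{ex}

\section{Powers of an arbitrary manifold}\label{sec:powers}
Without a curvature assumption, we have no form of bounded mass norm at our disposal. A bound on the Euclidean norm still gives superexponential growth.

\begin{theorem}\label{thm:powers}
For each $k$, there are constants $c_k,C_k>0$ such that every $k$-manifold $M$ satisfies
\[
(c_k\|M\|)^m\,(m!)^{\lceil k/2\rceil/2}\leq\|M^m\|\leq(C_k\|M\|)^m\,(m!)^{k/2}\qquad\text{for all }m\geq1.
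\]
If $k\geq2$ and $M$ has a metric of negative sectional curvature, then $\|M^m\|=(m!)^{k/2}e^{O(m)}$, where the implied constant depends on $M$.
\end{theorem}

The following bound is known from the theory of fermionic density matrices \cite{Bell,Yang}. We include a proof.

\begin{lemma}\label{lem:yang}
For each $k$, there is a constant $b_k$ such that $|\alpha\wedge\beta|^2\leq b_k\,n^{\lfloor k/2\rfloor}|\alpha|^2|\beta|^2$ for all $n\geq1$, all $\alpha\in\Lambda^k\R^n$ and all $\beta\in\Lambda\R^n$.
\end{lemma}
\begin{proof}
Let $A$ be the operator $\beta\mapsto\alpha\wedge\beta$, and let $\lambda_k$ be the least constant with $\|A\|^2\leq\lambda_k|\alpha|^2$ for all $\alpha\in\Lambda^k\R^n$. Then $\lambda_0=1$. For $S\subseteq\{1,\ldots,n\}$, let $\alpha_S$ be the contraction of $\alpha$ with the basis vectors indexed by $S$, and let $A_S$ be multiplication by $\alpha_S$. Note that $\sum_{|S|=j}|\alpha_S|^2=\binom kj|\alpha|^2$.

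For $k\geq1$, we have $k\alpha=\sum_ie_i\wedge\alpha_{\{i\}}$. The triangle and Cauchy--Schwarz inequalities give
\[
\lambda_k\leq\frac nk\lambda_{k-1}.
\]
Next, in the product $A^*A$, use the anticommutation relations to move all contractions to the right of all multiplications. This gives Wick's formula
\[
A^*A=\sum_{|S|\leq k}(-1)^{k-|S|}A_SA_S^*.
\]
If $k$ is odd, the term with $S=\emptyset$ is negative semidefinite, and so
\[
\lambda_k\leq\sum_{j=1}^k\binom kj\lambda_{k-j}.
\]
The lemma follows by induction, using the first recursion for even $k$ and the second for odd $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:powers}]
Let $n=km$, and note that $(m!)^k\leq n!\leq k^n(m!)^k$. The upper bound follows from Theorem~\ref{thm:upper}.

Let $c$ be an alternating $k$-cocycle of $\pi_1(M)$ with $\|c\|_\infty\leq1$. On the orthant containing a given face, the forms $dt_\gamma/\sqrt{t_\gamma}$ are orthonormal for the metric $\sum dt_\gamma^2/t_\gamma$. In this coframe, the coefficient of $W(c)$ indexed by a $k$-set $S$ has absolute value at most $k!\prod_{\gamma\in S}\sqrt{t_\gamma}$. Therefore
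\[
|W(c)|^2\leq(k!)^2\sum_{|S|=k}\prod_{\gamma\in S}t_\gamma\leq k!.
\]
By Lemmas~\ref{lem:fisher}(1) and~\ref{lem:yang}, Proposition~\ref{prop:wedge} applies to $m$ copies of $W(c)$ with $B=s_n\big(b_k\,k!\,n^{\lfloor k/2\rfloor}\big)^{m/2}$. Taking the supremum over $c$ and using Lemma~\ref{lem:sk}, we obtain
\[
\|M^m\|\geq\frac{\sqrt{n!}\;\|M\|^m}{\pi^n\big(b_k\,k!\,n^{\lfloor k/2\rfloor}\big)^{m/2}}.
\]
Since $n^m\leq(ek)^mm!$, this is the stated lower bound.

Suppose now that $M$ is negatively curved. If $k=2$, apply Theorem~\ref{thm:surfaces}. If $k\geq3$, rescale the metric so that the curvature is at most $-1$. Then Proposition~\ref{prop:bary}, Corollary~\ref{cor:mass} and Lemma~\ref{lem:sk} give $\|M^m\|\geq e^{-O(m)}\sqrt{n!}$.
\end{proof}

\section{Triangulations of finite covers}\label{sec:stable}
Let $\sigma(M)$ be the least number of $n$-simplices in a triangulation of $M$. Following \cite{FFM}, the \emph{stable complexity} $\sigma_\infty(M)$ is the infimum of $\sigma(M')/d$ over all finite covers $M'\to M$, where $d$ is the degree. The triangulations below are simplicial complexes, so the result also holds if more general triangulations are allowed.

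\begin{theorem}\label{thm:stable}
If $M$ is a hyperbolic manifold of dimension $n\geq2$, then
\[
\|M\|\leq\sigma_\infty(M)\leq\kappa_n\|M\|,
\]
where $\kappa_n\sim(2\pi n)^{-1/4}e^{n/2}$ is defined in \eqref{eq:kappa}.
\end{theorem}

We will interpret the expected determinant of Lemma~\ref{lem:det} as the density of vertices in a random tessellation. The construction is rounding by exponential clocks, as in \cite{BNS}. It is a discrete relative of the hyperbolic Poisson--Voronoi tessellation, whose face densities were computed in \cite{GKT} and which was applied to closed surfaces in \cite{BCP}.

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
The first inequality holds because a triangulation is a fundamental cycle and simplicial volume is multiplicative under finite covers.

Write $M=\G\backslash\Hy^n$. Fix a point $o$, a bounded fundamental domain $F\ni o$, and numbers $s>n-1$ and $0<\eps<1$. Put
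\[
f_\gamma(x)=\cosh^{-s}d(x,\gamma o),\qquad Z(x)=\sum_\gamma f_\gamma(x).
\]
The function $Z$ is finite, continuous and $\G$-invariant. Given weights $E_\gamma\in[\eps,1/\eps]$, let $V_\gamma$ be the set of points $x$ at which $\gamma$ minimizes $E_\gamma/f_\gamma(x)$. There is a number $R$, independent of the weights, such that $V_\gamma\subset B(\gamma o,R)$ for all $\gamma$. We take $R$ larger than both $1/\eps$ and the diameter of $F$. In the hyperboloid model, $\ell_\gamma(x)=\cosh d(x,\gamma o)$ is a linear function of $x\in\R^{n+1}$, and $(E_\gamma/f_\gamma)^{1/s}=E_\gamma^{1/s}\ell_\gamma$. So the nonempty sets $V_\gamma$ form a locally finite tessellation by convex polytopes.

Since $\G$ is residually finite, it has a subgroup $\G'$ of finite index whose nontrivial elements move every point by more than $10R$. Let $E_\gamma$ depend only on the coset $\G'\gamma$. Choose these weights independently, from the standard exponential law conditioned to lie in $[\eps,1/\eps]$. The tessellation is then $\G'$-invariant.

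We claim that almost surely, whenever several cells have a common point, the corresponding functions $\ell_\gamma$ are linearly independent. If not, there is a minimal linear relation $\sum u_\gamma\ell_\gamma=0$ among them. Evaluating it at the common point gives $\sum u_\gamma E_\gamma^{-1/s}=0$. The weights involved are independent and have densities, and up to scale there are only countably many minimal relations. This proves the claim. It follows that the tessellation is simple. By the choice of $\G'$, its dual descends to a simplicial triangulation of $\G'\backslash\Hy^n$, with one $n$-simplex for each vertex of the quotient tessellation.

It remains to bound the expected number $\nu_\eps$ of vertices in $F$. The same bound will apply to each translate of $F$, and hence to $\sigma_\infty(M)$. Let $\Lambda$ be the set of $\gamma$ with $d(\gamma o,F)\leq R$. The weights indexed by $\Lambda$ are independent. At a vertex $x\in F$, there are $\gamma_0,\ldots,\gamma_n\in\Lambda$ and $u>0$ such that
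\[
E_{\gamma_j}=uf_{\gamma_j}(x)\ \text{ for all }j,\qquad E_\gamma>uf_\gamma(x)\ \text{ for all other }\gamma\in\Lambda.
\]
The map $(u,x)\mapsto(uf_{\gamma_j}(x))_j$ has Jacobian $u^n|D|\prod_jf_{\gamma_j}$, where $D=D(d\log f_{\gamma_0},\ldots,d\log f_{\gamma_n})$ is computed in an orthonormal frame. With $w_\eps=e^{-\eps}-e^{-1/\eps}$, each weight has density at most $e^{-y}/w_\eps$ at $y$, and it exceeds $y$ with probability at most $e^{-(y-\eps)_+}$. The area formula gives
\[
\nu_\eps\leq\frac{w_\eps^{-n-1}}{(n+1)!}\int_F\sum_{\gamma_0,\ldots,\gamma_n\in\G}|D|\prod_{j=0}^nf_{\gamma_j}\int_0^\infty u^n\exp\Big(-\sum_{\gamma\in\Lambda}(uf_\gamma-\eps)_+\Big)\,du\,dx.
\]
Let $\eps\to0$. The exponential tends to $e^{-uZ}$. It is at most $e^{1-uf_1}$, where the function $f_1$ of the identity element is bounded below on $F$. Also $D$ is bounded, since $|d\log f_\gamma|\leq s$. By dominated convergence and $\int_0^\infty u^ne^{-uZ}du=n!/Z^{n+1}$, the right side tends to
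\[
\int_F\frac1{n+1}\,\E|D|\,dx,
\]
where $\gamma_0,\ldots,\gamma_n$ are independent with law $f_\gamma(x)/Z(x)$. The covariance matrix of $d\log f_\gamma$ has trace at most $s^2$, and so determinant at most $(s^2/n)^n$. By Lemma~\ref{lem:det},
\[
\sigma_\infty(M)\leq\sqrt{\frac{n!}{n+1}}\,\Big(\frac s{\sqrt n}\Big)^n\Vol(M).
\]
Let $s\to n-1$ and use $\Vol(M)=v_n\|M\|$.
\end{proof}

\section{Further directions}\label{sec:further}
By Theorem~\ref{thm:surfaces} and Stirling's formula, every limit point of $(\rho_m/m!)^{1/m}$ lies between $3\sqrt3/(4e)=0.477\ldots$ and $\pi$.

\begin{problem}
Show that $(\rho_m/m!)^{1/m}$ converges, and find the limit.
\end{problem}

For a general manifold, the two exponents in Theorem~\ref{thm:powers} do not agree.

\begin{question}
Is $\|M^m\|=(m!)^{k/2}e^{O(m)}$ for every $k$-manifold $M$ with $\|M\|>0$?
\end{question}

Up to polynomial factors, $\kappa_n$ is the ratio between the volume of a regular simplex inscribed in the unit sphere of $\R^n$ and the root mean square volume of a random inscribed simplex. Efficient cycles on hyperbolic manifolds consist of nearly regular simplices, whereas ours consist of random ones. It would be interesting to know whether this loss is necessary.

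\begin{question}
Can $\kappa_n$ be replaced by $1$ in Corollary~\ref{cor:ricci}? Can it be replaced by $e^{o(n)}$ in Theorem~\ref{thm:stable}?
\end{question}

\end{document}
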